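\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newcommand{\BF}{\mathbb F}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BX}{\mathbb X}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CE}{\mathcal E}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CR}{\mathcal R}
\newcommand{\CX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\tr}{{}^t}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
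\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\begin{document}

\title{On Rapoport--Zink spaces over close local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a $p$-adic field with ring of integers $O$, uniformizer $\pi$, residue field $\BF_q$ and absolute ramification index $e$. Then $O/\pi^e=\BF_q[\pi]/\pi^e$. According to the principle of \emph{close local fields}, which goes back to Krasner, any bounded piece of the arithmetic of $F$ should therefore agree, for large $e$, with the corresponding piece for $\BF_q((\pi))$. Deligne \cite{De} proved this for Galois groups and Kazhdan \cite{Ka} for Hecke algebras. Geometric forms of the principle are recent. Li-Huerta \cite{LH} established one for the Fargues--Scholze correspondence. Bartling and Ito \cite{BI} established one for affine Springer fibers, and used it to transfer fundamental lemmas to positive characteristic.

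This raises the question whether the principle holds for Rapoport--Zink spaces \emph{as formal schemes}, and for the intersection numbers of cycles on them. The two moduli problems to be compared are of a different nature. Over $F$ one classifies formal $O$-modules with a quasi-isogeny \cite{RZ}. Over $\BF_q((\pi))$ one classifies local shtukas, i.e., certain lattices in $R((\pi))^n$, cf.\ \cite{HV,AH}. Over perfect rings both are problems about lattices. But intersection numbers measure nilpotents, which perfect rings do not see. Over a non-reduced ring the Witt vectors have $\pi$-torsion, and a formal $O$-module is no longer a lattice in its isocrystal.

We answer this question affirmatively, for odd $p$, for the spaces of formal $O$-modules of any height, dimension and isogeny class, and for the basic unramified unitary spaces of any signature. In rough terms the result is the following.

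\begin{theorem}
Fix a bound on the quasi-isogeny and an integer $j$. If $F$ is sufficiently ramified, the $j$-th infinitesimal neighbourhoods of the bounded parts of the Rapoport--Zink spaces for $F$ and for $\BF_q((\pi))$ are isomorphic schemes. The isomorphisms respect direct sums and the actions of the groups of self-quasi-isogenies. They preserve the intersection numbers of corresponding regularly embedded cycles with bounded intersection.
\end{theorem}

The precise statements are Theorems \ref{mainA} and \ref{mainB}. The comparison of spaces extends to linear spaces of parahoric level, cf.\ Corollary \ref{equalizer}. We do not treat other reductive groups, nor level structures in the generic fiber. For a fixed field, the local constancy of intersection numbers as functions of a group element is due to Mihatsch \cite{M2}.

As an application we deduce the Arithmetic Fundamental Lemma (AFL) over $\BF_q((\pi))$ from the $p$-adic AFL. The function field case was announced earlier by Yun, with a sketch of a global geometric proof, cf.\ \cite{Y}. We also do not claim the idea of approaching it through close fields. It is the arithmetic analogue of \cite{BI}, and to our knowledge it has been considered by Bartling and Mihatsch, though we know of no written account.

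The proof rests on the following observation. If $R$ is semiperfect, the Teichm\"uller map is additive modulo $p$. Hence the structure matrix of a shtuka over $R$ can be read as the structure matrix of a display modulo $\pi^e$. We correct it to an exact solution of the moduli problem, prove that the resulting point does not depend on the correction, and descend. The matrix description of displays and the adjoint nilpotence condition are taken from B\"ultel and Pappas \cite{BP}. The use of semiperfect rings follows Lau \cite{La}. The independence statement is a relative of Zink's lifting theorem \cite{Zi} and of the results of Lau and Zink on truncated displays \cite{LZ}; what matters here is that all constants are independent of $F$.

In section \ref{s:formu} we define the spaces and state the results. Section \ref{s:matrices} puts both moduli problems into the same matrix form, and section \ref{s:rigid} contains the rigidity lemma. The comparison morphism is constructed in section \ref{s:comp}. Section \ref{s:int} treats intersection numbers, and section \ref{s:afl} the AFL.

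\section{Formulation of the main results}\label{s:formu}

Let $q$ be a power of an odd prime $p$ and let $k=\bar\BF_q$. For each integer $e\geq1$ let $F_e$ be an arbitrary $p$-adic field with residue field $\BF_q$ and ramification index at least $e$, with a chosen uniformizer $\pi$. Let $F_\infty=\BF_q((\pi))$. For $e\le\infty$ we denote by $O_e$ the ring of integers, by $\breve F_e\supset\breve O_e$ the completed maximal unramified extension, by $\sigma$ its Frobenius, and by $E_e\subset\breve F_e$ the quadratic subextension. We put
$$
\Lambda_m=k[\zeta]/\zeta^m=\breve O_e/\pi^m\qquad(m\le e),
$$
where $\zeta$ is the class of $\pi$. A $\Lambda_m$-algebra $R$ is thus an $\breve O_e$-algebra for all $e\geq m$. We write $\bar R=R/\zeta R$.

Elements $x_e\in\breve F_e$, given for $e\gg0$, \emph{converge} to $x_\infty\in\breve F_\infty$ if there is $c$ with the following property: for every $m$ and all $e\gg0$, the elements $\pi^cx_e$ and $\pi^cx_\infty$ are integral and have the same image in $\Lambda_m$. Convergence is compatible with the field operations and with $\sigma$. Any element $\sum c_i\pi^i\in\breve F_\infty$ is the limit of the elements $\sum[c_i]\pi^i$.

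Fix $0\le r\le n$ and put $\mu(x)=\diag(x\cdot 1_r,1_{n-r})$. We treat two cases simultaneously.

\smallskip
\noindent\emph{The linear case.} Here $b=w\mu(\pi)$, where $w$ is a permutation matrix with no cycle contained in $\{1,\dots,r\}$. Then $b\sigma$ has slopes in $[0,1)$. It is the Frobenius of the covariant Dieudonn\'e module of a strict formal $O_e$-module $\BX$ over $k$ of relative height $n$ and dimension $n-r$, and every isogeny class arises in this way. For $g\in\GL_n$ we put $g^*=g^{-1}$.

\smallskip
\noindent\emph{The unitary case.} Here $b=\mu(\pi)$ and $g^*=\tr g$. We let $\BX$ be the supersingular strict formal $O_e$-module of relative height $2n$, with $O_{E_e}$-action of signature $(r,n-r)$ and compatible principal polarization, which is described in section \ref{s:matrices}.

\smallskip
For $e<\infty$ let $\CN_e$ be the Rapoport--Zink space of $\BX$. Its $R$-points are the strict formal $O_e$-modules over $R$ with a quasi-isogeny to $\BX$ over $\bar R$. In the unitary case they carry the same structures as $\BX$, and the quasi-isogeny preserves these. This is a separated formal scheme, locally formally of finite type and formally smooth of relative dimension $r(n-r)$ over $\Spf\breve O_e$, cf.\ \cite{RZ,ACZ,M1}.

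Now let $e=\infty$. For a $\Lambda_m$-algebra $R$, let $\sigma(\sum a_i\pi^i)=\sum a_i^q\pi^i$ on $R((\pi))$, and let $\xi=\pi-\zeta$. For an $R[[\pi]]$-lattice $M\subset R((\pi))^n$, let $M^\sharp$ be the lattice generated by $b\sigma(M)$ in the linear case, and the dual of this lattice under $\tr x y$ in the unitary case. Put
$$
\CN_\infty(R)=\{M\mid \xi M\subset M^\sharp\subset M,\ \ M/M^\sharp\text{ is locally free of rank $r$ over }R\}.
$$
This is the Rapoport--Zink space of local shtukas for $\GL_n$, resp.\ $\mathrm U_n$. It is a separated formal scheme, locally formally of finite type over $\Spf k[[\zeta]]$, cf.\ \cite{HV,AH}.

For all $e\le\infty$ the group $J_e=\{\gamma\in\GL_n(\breve F_e)\mid\gamma^*b\sigma(\gamma)=b\}$ acts on $\CN_e$. Two spaces of the same case have a direct sum morphism $\CN_e\times\CN_e'\to\CN_e''$, where $b''=b\oplus b'$ up to the order of the basis. With $K_e=\GL_n(\breve O_e)$ we have
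\begin{equation}\label{points}
\CN_e(k)=\{P=g\breve O_e^n\mid g^*b\sigma(g)\in K_e\mu(\pi)K_e\},
\end{equation}
by Dieudonn\'e theory for $e<\infty$, and via $P=M^\sharp$ for $e=\infty$. Let $\CN_e^a$ be the reduced closed subscheme on which $\pi^a\breve O_e^n\subset P\subset\pi^{-a}\breve O_e^n$. For a closed subscheme $T$ of a formal scheme, $T^{(j)}$ denotes the subscheme defined by the $j$-th power of its ideal.

\begin{theorem}\label{mainA}
For every quasi-compact closed subscheme $T\subset\CN_\infty$ there are closed immersions
$$
f_e\colon T\longrightarrow\CN_e\qquad(e\gg0)
$$
over $\Spf\breve O_e$, such that each of the following statements holds for $e\gg0$.
\begin{enumerate}
\item The $f_e$ are compatible with a given inclusion $T\subset T'$.
\item $f_e(\CN_\infty^a)=\CN_e^a$.
\item $f_e(T^{(j)})=f_e(T)^{(j)}$.
\item The $f_e$ commute with direct sums. If $\gamma_e\in J_e$ converges to $\gamma_\infty\in J_\infty$, then $\gamma_e\circ f_e=f_e\circ\gamma_\infty$ on $T$.
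\end{enumerate}
In particular, for given $a$ and $j$ we have $(\CN_\infty^a)^{(j)}\simeq(\CN_e^a)^{(j)}$ for $e\gg0$.
\end{theorem}

Let $\CX_e$ be a finite product of such spaces over $\Spf \breve O_e$. We define $\CX_e^a$ and $f_e$ factor by factor.

\begin{definition}
Closed formal subschemes $Y_e\subset\CX_e$ \emph{converge} to $Y_\infty\subset\CX_\infty$ if, for every quasi-compact closed subscheme $T\subset\CX_\infty$, we have $f_e^{-1}(Y_e)=T\cap Y_\infty$ for $e\gg0$.
\end{definition}

\begin{corollary}\label{equalizer}
Let $\alpha_e,\beta_e\colon\CX_e\to\CX_e'$ be built from projections, direct sums and convergent elements of the groups $J_e$. Then their equalizers converge. In the linear case, if quasi-homomorphisms $\varphi_e\colon\BX\to\BX'$ converge, then so do the loci in $\CN_e\times\CN_e'$ on which $\varphi_e$ lifts to a homomorphism.
\end{corollary}

\begin{proof}
The first assertion follows from (iv), because the $f_e$ are monomorphisms. The second is a special case: $\varphi_e$ lifts if and only if $\left(\begin{smallmatrix}1&0\\ \varphi_e&1\end{smallmatrix}\right)$ fixes the direct sum.
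\end{proof}

This applies for instance to the spaces of chains of isogenies, i.e., to the linear spaces of parahoric level.

\begin{theorem}\label{mainB}
Let $Y_{i,e}\subset\CX_e$, $e\le\infty$, be finitely many convergent families of closed formal subschemes. Assume that $Y_{i,e}$ is locally defined by a regular sequence whose length depends only on $i$. Put $Z_e=\bigcap_iY_{i,e}$. Assume that $Z_\infty$ is a quasi-compact scheme, and that $Z_e(k)\subset\CX_e^a(k)$ for some $a$ and all $e\gg0$.

Then for $e\gg0$ the morphism $f_e$ is an isomorphism $Z_\infty\simeq Z_e$ of projective schemes, and it identifies the classes of $\bigotimes_i^{\mathbb L}\CO_{Y_{i,\infty}}$ and $\bigotimes_i^{\mathbb L}\CO_{Y_{i,e}}$ in the Grothendieck group $G_0$ of coherent sheaves. In particular,
$$
\chi\Big(\CX_\infty,\bigotimes\nolimits_i^{\mathbb L}\CO_{Y_{i,\infty}}\Big)=\chi\Big(\CX_e,\bigotimes\nolimits_i^{\mathbb L}\CO_{Y_{i,e}}\Big).
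$$
\end{theorem}

\section{Shtukas and displays}\label{s:matrices}

In this section and the next, $R$ is a $\Lambda_m$-algebra. We write $n\times n$ matrices in blocks $h_{11},h_{12},h_{21},h_{22}$, according to $n=r+(n-r)$.

A \emph{shtuka pair} over $R$ is an element $(g,U)\in\GL_n(R((\pi)))\times\GL_n(R[[\pi]])$ with
\begin{equation}\label{shtpair}
g^*b\,\sigma(g)=U\mu(\sigma\xi).
\end{equation}
It defines the point $M=g\mu(\xi)^{-1}R[[\pi]]^n$ of $\CN_\infty$, for which $M^\sharp=gR[[\pi]]^n$. Zariski locally every point arises in this way: take a basis of $M^\sharp$ whose first $r$ members lift a basis of the direct summand $\xi M/\xi M^\sharp$ of $M^\sharp/\xi M^\sharp$. The other pairs defining the same point are the
\begin{equation}\label{shtchange}
\big(gh,\ h^*U\Phi_\infty(h)\big),\qquad
\Phi_\infty(h)=\begin{pmatrix}\sigma h_{11}&\sigma(\xi)\,\sigma h_{12}\\ \sigma y&\sigma h_{22}\end{pmatrix},
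\end{equation}
where $h\in\GL_n(R[[\pi]])$ and $h_{21}=\xi y$.

We call a pair \emph{$a$-bounded} if $\pi^ag$ and $\pi^ag^{-1}$ are integral. This condition and $\zeta^m=0$ define a closed subscheme $\CN_\infty^{a,m}$ of $\CN_\infty$. It is closed in a bounded part of the affine Grassmannian, hence projective over $\Lambda_m$. Every quasi-compact closed subscheme of $\CN_\infty$ lies in some $\CN_\infty^{a,m}$.

If $\fa\subset R$ has square zero, then $M^\sharp$ depends only on $M$ modulo $\fa$. Therefore the liftings to $R$ of a point over $R/\fa$ correspond to the liftings of the direct summand $\xi M/\xi M^\sharp$. Hence $\CN_\infty$ is formally smooth of relative dimension $r(n-r)$ over $k[[\zeta]]$. Its relative tangent vectors at a $k$-point $(g,U)$ are given by the pairs
\begin{equation}\label{tangent}
(g\,n_y,\ n_y^*U),\qquad n_y=\begin{pmatrix}1&0\\ \epsilon y&1\end{pmatrix},
\end{equation}
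over $k[\epsilon]/\epsilon^2$, where $y$ is a matrix over $k$. These are $a$-bounded if $(g,U)$ is.

\medskip
Now let $m\le e<\infty$. Let $W=W(R)$ be the ring of Witt vectors relative to $(O_e,\pi)$, with Frobenius $\sigma$ and Verschiebung $V$, cf.\ \cite{Dr}. Both are $O_e$-linear, and $\sigma V=\pi$ and $V(x)y=V(x\sigma y)$. The Cartier morphism makes $W$ an $\breve O_e$-algebra, compatibly with $\sigma$ and with Teichm\"uller representatives. We define $\theta\in W$ by
$$
\pi-[\zeta]=V(\theta).
$$
Its image in $R$ is the unit $1-\zeta^{q-1}$. For $c\geq 0$ and an ideal $\fa\subset R$, put
$$
\fn_c=\{x\in R\mid x^{q^c}\in\zeta R\},\qquad \fa'=\zeta\fa+(x^q\mid x\in\fa).
$$

\begin{lemma}\label{witt}
\begin{enumerate}
\item $\pi^{lm}W\subset V^lW$ for all $l$. An element of $W$ is a unit if its image in $R$ is a unit.
\item The kernel of $\pi^c$ on $W$ lies in $W(\fn_c)$, and $W(\fn_c)$ maps to zero in $W(\bar R)[1/\pi]$.
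\item $\sigma W(\fa)\subset W(\fa')$. Applying $\fa\mapsto\fa'$ to $\fn_c$ yields zero after $c+m$ steps.
\item If $R$ is semiperfect, i.e., if $x\mapsto x^p$ is surjective, then
$$
\kappa\colon R[[\pi]]\to W/\pi^eW,\qquad \sum a_i\pi^i\mapsto\sum[a_i]\pi^i,
$$
is a ring homomorphism which commutes with $\sigma$, and $\kappa(\sigma\xi)=\pi\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $\pi^m\in VW$ because $\zeta^m=0$, and the first claim follows by induction. Since $(VW)^{i+1}\subset\pi^iW$, the ideal $VW$ is nilpotent modulo each $V^lW$. This gives the second claim.

(ii) In $W(\bar R)$ we have $\pi^c(x_0,x_1,\dots)=V^c(x_0^{q^c},x_1^{q^c},\dots)$.

(iii) The $i$-th component of $\sigma x$ is $x_i^q+\zeta P_i(x)$, for a polynomial $P_i$ without constant term. After $c$ steps the ideal $\fn_c$ is carried into $\zeta R$, and each further step gains a factor $\zeta$.

(iv) There is a ring homomorphism from the $p$-typical Witt ring of $R$ to $W$ which preserves Teichm\"uller representatives, cf.\ \cite[Prop.~1.2]{Dr}. As $R$ is semiperfect of characteristic $p$, the image of the $p$-typical Verschiebung is generated by $p$. Hence $[x+y]-[x]-[y]\in pW\subset\pi^eW$. The remaining claims follow from $\sigma[x]=[x^q]$ and $\sigma V=\pi$.
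\end{proof}

We use the theorem of Ahsendorf, Cheng and Zink \cite[Thm.~1.1]{ACZ}: over an $O_e$-algebra in which $\pi$ is nilpotent, nilpotent $O_e$-displays are equivalent to $\pi$-divisible strict formal $O_e$-modules. As in \cite{M1}, a principal polarization corresponds to a perfect alternating form on the display which satisfies $V\langle\dot Fx,\dot Fy\rangle=\langle x,y\rangle$ on the domain of $\dot F$.

A matrix $U\in\GL_n(W)$ defines a display. In the linear case it is
$$
P=W^n,\quad Q=W^r\oplus(VW)^{n-r},\quad F=U\mu(\pi)\sigma,\quad \dot F(x,Vy)=U(\sigma x,y).
$$
In the unitary case the underlying module is $P\oplus P^\vee$, with its standard alternating form. The same formulas define maps $F\colon P\to P^\vee$ and $\dot F\colon Q\to P^\vee$. On $(VW)^r\oplus W^{n-r}\subset P^\vee$ we put $\dot F(Vx,y)=-\tr U^{-1}(x,\sigma y)\in P$. The ring $O_{E_e}$ acts on $P^\vee$ through $O_{E_e}\subset \breve O_e$, and on $P$ through the conjugate embedding. The framing object $\BX$ belongs to $U=b\mu(\pi)^{-1}$.

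The isomorphisms between these displays, with their structures, are given on $P$ by the $h\in\GL_n(W)$ such that $h_{21}$ has entries in $VW$. We call such $h$ \emph{admissible}. They change $U$ into $h^*U\Phi(h)$, where
\begin{equation}\label{Phi}
\Phi(h)=\begin{pmatrix}\sigma h_{11}&\pi\sigma h_{12}\\ V^{-1}h_{21}&\sigma h_{22}\end{pmatrix},
\qquad \Phi(h)\mu(\pi)=\mu(\pi)\sigma(h).
\end{equation}

A \emph{display pair} is an element $(g,U)\in\GL_n(W(\bar R)[1/\pi])\times\GL_n(W)$ with
$$
g^*b\,\sigma(g)=U\mu(\pi)\quad\text{over }W(\bar R)[1/\pi].
$$
Then $g$, resp.\ $g\oplus\tr g^{-1}$, commutes with $F$. Since $F=\pi\dot F$, a multiple of it by a power of $\pi$ is a homomorphism of displays over $\bar R$, and likewise for its inverse. So it is a quasi-isogeny to the display of $\BX$. In particular the display of $U$ is nilpotent, since this can be checked at geometric points. We obtain a point $[g,U]\in\CN_e(R)$, and for admissible $h$,
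\begin{equation}\label{dispchange}
[gh,\ h^*U\Phi(h)]=[g,U].
\end{equation}

\section{The rigidity lemma}\label{s:rigid}

In a display pair, $g$ determines $U$ only up to $\pi$-power torsion. We show that torsion of bounded exponent has no effect on $[g,U]$ if it lies deep enough in the $V$-filtration.

For a matrix $\delta$ put $\delta^\dagger=-\delta$ in the linear case and $\delta^\dagger=\tr\delta$ in the unitary case. For an invertible matrix $U$ over any ring, let $C(U)$ be the matrix of the linear map
$$
y\longmapsto\Big(\Big(U\begin{pmatrix}0&0\\y&0\end{pmatrix}U^{-1}\Big)^\dagger\Big)_{21}
$$
on $(n-r)\times r$ matrices. If $U$ has entries in $W$ or in $R[[\pi]]$, let $\bar C$ be the image of $C(U)$ over $\bar R$. We call $U$ \emph{$\nu$-nilpotent} if $\bar C\,\bar C^{(q)}\cdots\bar C^{(q^{\nu-1})}=0$, where the powers in parentheses are taken entrywise.

\begin{lemma}\label{nilp}
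There is $\nu=\nu(a)\geq1$ such that $U$ is $\nu$-nilpotent for every $a$-bounded shtuka pair $(g,U)$.
\end{lemma}

\begin{proof}
We may assume $\zeta=0$. For $B\in\GL_n(R((\pi)))$ consider the $\sigma$-linear operator $A_B(Y)=\pi(B\sigma(Y)B^{-1})^\dagger$ on matrices. For $B=U\mu(\pi)$, equation \eqref{shtpair} gives
$$
A_B=\Ad(g)^{-1}\circ A_b\circ\Ad(g).
$$
All slopes of $A_b$ are positive. In the linear case this holds because $b\sigma$ has slopes in $[0,1)$. In the unitary case $A_b^2=\pi^2\sigma^2$. Choose $\nu$ such that $A_b^\nu$ is divisible by $\pi^{4a+1}$. Then $A_B^\nu\equiv0$ modulo $\pi$. On the other hand $A_B$ is integral, and modulo $\pi$ it is given by
$$
Y\mapsto\big(U\left(\begin{smallmatrix}0&0\\ \sigma Y_{21}&0\end{smallmatrix}\right)U^{-1}\big)^\dagger .
$$
The claim follows by taking the lower left block.
\end{proof}

We will use the following computation twice. Let $\fa\subset R$ be an ideal with $\fa'=0$. Then $\sigma$ kills $W(\fa)$, and hence $VW\cdot W(\fa)=0$. Let $\delta$ be a matrix over $W(\fa)$ such that $\delta_{21}$ has entries in $VW$. Assume that the entries of $\delta$ annihilate $W(\fa)$; this is automatic if they all lie in $VW$. Then
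\begin{equation}\label{linear}
(1+\delta)^*\,U\,\Phi(1+\delta)=U+(\delta+L\delta)^\dagger U,\qquad
L\delta=\Big(U\begin{pmatrix}0&0\\V^{-1}\delta_{21}&0\end{pmatrix}U^{-1}\Big)^\dagger .
\end{equation}

\begin{proposition}\label{rigid}
Let $(g,U_1)$ and $(g,U_2)$ be display pairs over $R$, with $U_1$ $\nu$-nilpotent. Assume that
$$
U_1\equiv U_2 \bmod V^lW(\fn_c),\qquad l>(c+m)(\nu m+1).
$$
Then $[g,U_1]=[g,U_2]$.
\end{proposition}

\begin{proof}
Put $d=\nu m$. Suppose that $U_1\equiv U_2$ modulo $V^lW(\fa)$, for some ideal $\fa\subset\fn_c$ and some $l>d+1$. We will find $U_1'$ such that
$$
[g,U_1']=[g,U_1],\qquad U_1'\equiv U_2\bmod V^{l-d-1}W(\fa').
$$
Then $U_1'$ is again $\nu$-nilpotent, and by Lemma \ref{witt} (iii) the proposition follows in $c+m$ steps.

We first work over $R/\fa'$, and use \eqref{linear} with $U=U_1$. Let $C=C(U_1)$ and $C_i=C\sigma(C)\cdots\sigma^{i-1}(C)$. The zeroth Witt components of the entries of $C_\nu$ are divisible by $\zeta$, and the same then holds for each $\sigma^i(C_\nu)$. Hence $C_d$ has entries in $VW$.

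The additive operator $L$ lowers the $V$-filtration by at most one, and $L\delta$ depends only on $\delta_{21}$. If $\delta$ has entries in $V^lW(\fa)$, then
$$
(L^d\delta)_{21}=C_d\,V^{-d}\delta_{21}=0,
$$
and so $L^{d+1}\delta=0$. Let $\eta=(U_2U_1^{-1}-1)^\dagger$ and $\delta=\sum_{i=0}^d(-L)^i\eta$. Then $\delta$ has entries in $V^{l-d}W(\fa)$, and $\delta+L\delta=\eta$.

Lift $\delta$ to a matrix with entries in the ideal $V^{l-d}W(\fa)$ of $W(R)$, and put
$$
U_1'=(1+\delta)^*U_1\Phi(1+\delta).
$$
By \eqref{linear} we have $U_1'\equiv U_2$ modulo $W(\fa')$. By \eqref{Phi} we have $U_1'\equiv U_1\equiv U_2$ modulo $V^{l-d-1}W$. Together these give the required congruence. Finally $g(1+\delta)=g$ by Lemma \ref{witt} (ii), so that $[g,U_1']=[g,U_1]$ by \eqref{dispchange}.
\end{proof}

\section{The comparison morphism}\label{s:comp}

In this section we prove Theorem \ref{mainA}.

\begin{definition}
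Let $R$ be a semiperfect $\Lambda_m$-algebra, let $(g,U)$ be an $a$-bounded shtuka pair over $R$, and let $1\le N\le e$. A \emph{lift of precision $N$} is a triple $(X,X',\tilde U)$ of matrices over $W(R)$ such that
\begin{gather}
XX'=\pi^{2a},\qquad X^\star\, b\,\sigma(X)=\pi^{2a}\tilde U\mu(\pi),\label{exact}\\
X\equiv\kappa(\pi^ag),\qquad \tilde U\equiv\kappa(U)\mu(\theta)\pmod{\pi^N}.\label{approx}
\end{gather}
Here $X^\star=X'$ in the linear case and $X^\star=\tr X$ in the unitary case.
\end{definition}

The matrices $\tilde U$ and $U$ have the same image over $\bar R$. Hence $\tilde U$ is invertible and $\nu(a)$-nilpotent. A lift therefore defines a point $[\pi^{-a}X,\tilde U]\in\CN_e(R)$. If $h$ is admissible, the \emph{translate}
$$
\big(Xh,\ h^{-1}X',\ h^*\tilde U\Phi(h)\big)
$$
again satisfies \eqref{exact}, and defines the same point.

\begin{lemma}\label{exist}
If $e\geq\max(m,4a+2)$, there is a lift of precision $e-4a-1$.
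\end{lemma}

\begin{proof}
Choose matrices $X,X_0',U_0$ over $W$ which reduce modulo $\pi^e$ to $\kappa(\pi^ag)$, $\kappa(\pi^ag^{-1})$ and $\kappa(U)\mu(\theta)$. Then $XX_0'=\pi^{2a}(1+\pi^{e-2a}Y)$ for some $Y$. Put $X'=X_0'(1+\pi^{e-2a}Y)^{-1}$. Multiplying \eqref{shtpair} by $\pi^{2a}$ and applying $\kappa$, we find
$$
X^\star b\,\sigma(X)=\pi^{2a}U_0\mu(\pi)+\pi^{e-2a}Y'
$$
for some $Y'$. Now take $\tilde U=U_0+\pi^{e-4a-1}Y'\diag(1_r,\pi\cdot1_{n-r})$.
\end{proof}

\begin{proposition}\label{unique}
There is $N_0=N_0(a,m)$, independent of $e$ and $R$, such that the point of $\CN_e(R)$ defined by a lift of precision $N\geq N_0$ depends only on the point of $\CN_\infty^{a,m}(R)$ defined by $(g,U)$.
\end{proposition}

\begin{proof}
Let $h$ be as in \eqref{shtchange}. Lift $\kappa(h)$ to a matrix $\tilde h$ with
$$
\tilde h_{21}=(\pi-[\zeta])\tilde y=V(\theta\sigma\tilde y),
$$
where $\tilde y$ lifts $\kappa(y)$. Then $\tilde h$ is admissible. Comparing \eqref{shtchange} with \eqref{Phi}, we get
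$$
\mu(\theta)\Phi(\tilde h)\equiv\kappa(\Phi_\infty(h))\mu(\theta)\pmod{\pi^e}.
$$
So translation by $\tilde h$ carries lifts of $(g,U)$ to lifts of the pair \eqref{shtchange}, of the same precision. It therefore suffices to compare two lifts $(X_i,X_i',\tilde U_i)$, $i=1,2$, of the same pair. Put
$$
c=2a(n+1)+1,\qquad l=(c+m)(\nu(a)m+1)+1,\qquad N_0=2a+m+lm .
$$
Write $X_2=X_1+\pi^NY$. Then $X_2=X_1h$ with $h=1+\pi^{N-2a}X_1'Y$. Since $\pi^m\in VW$, the matrix $h$ is admissible, and $\Phi(h)\equiv1$ modulo $\pi^{N-2a-m}$. After translating the first lift by $h$ we have
$$
X_1=X_2=:X,\qquad \tilde U_1\equiv\tilde U_2\pmod{\pi^{lm}}.
$$
Now $X(X_1'-X_2')=0$ and $\det X$ divides $\pi^{2an}$. Hence $\pi^{2an}(X_1'-X_2')=0$, and \eqref{exact} gives $\pi^c(\tilde U_1-\tilde U_2)=0$. By Lemma \ref{witt} (i) and (ii) we obtain $\tilde U_1\equiv\tilde U_2$ modulo $V^lW(\fn_c)$. We conclude by Proposition \ref{rigid}.
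\end{proof}

Let $T=\CN_\infty^{a,m}$ and $e\geq N_0(a,m)+4a+1$. Cover $T$ by finitely many affine open subsets over which the universal point comes from a pair, and adjoin all $p$-power roots of a set of algebra generators of each. We obtain a faithfully flat morphism $\Spec R_0\to T$ with $R_0$ semiperfect. Lemma \ref{exist} gives a point of $\CN_e(R_0)$.

For any $\Spec R\to T$ with $R$ semiperfect, the scheme $\Spec R\times_T\Spec R_0$ is the spectrum of a quotient of $R\otimes_kR_0$, which is again semiperfect. Taking $R=R_0$, we see from Proposition \ref{unique} that our point descends to a morphism
$$
f_e\colon T\longrightarrow\CN_e .
$$
Taking $R$ arbitrary, we obtain the following characterization.

\smallskip
\noindent$(\ast)$ \emph{If $R$ is semiperfect and $x\in T(R)$ comes from a pair, then $f_e(x)$ is the point defined by any lift of precision at least $N_0$ of this pair.}

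\begin{proposition}\label{closed}
The morphism $f_e$ is a closed immersion, and $f_e(T(k))=\CN_e^a(k)$. For each $x\in T(k)$ there is an isomorphism of $\Lambda_m$-algebras
\begin{equation}\label{localiso}
\hat\CO_{\CN_e,f_e(x)}/\pi^m\simeq\hat\CO_{\CN_\infty,x}/\zeta^m
\end{equation}
which is compatible with the surjections of both sides onto $\hat\CO_{T,x}$.
\end{proposition}

\begin{proof}
The lattices between $\pi^a\breve O_e^n$ and $\pi^{-a}\breve O_e^n$ correspond to the submodules of $\Lambda_{2a}^n$, and likewise for $e=\infty$. The condition in \eqref{points} depends only on $\pi^ag$ modulo $\pi^{4a+2}$. This gives a bijection $T(k)\simeq\CN_e^a(k)$. By $(\ast)$ for $R=k$, it is the map induced by $f_e$.

Next consider the tangent vector \eqref{tangent} at $x=(g,U)$. Let $(X,X',\tilde U)$ be a lift of $(g,U)$ over $k$, and let $\tilde n$ be the entrywise Teichm\"uller lift of $n_y$. Since $\sigma\tilde n=1$, the triple $(X\tilde n,\tilde n^{-1}X',\tilde n^*\tilde U)$ is a lift of \eqref{tangent} over $k[\epsilon^{1/p^\infty}]/\epsilon^2$. By $(\ast)$ and faithful flatness, the image of the tangent vector is $[\pi^{-a}X,\tilde n^*\tilde U]$.

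Suppose that this image is the zero vector. Then $\tilde n^*\tilde U=h^*\tilde U\Phi(h)$ for an admissible $h=1+\delta$ such that $\delta$ has entries in $W(\epsilon k)$. This ideal has square zero, so \eqref{linear} applies and yields $\delta+L\delta=\tilde n-1$. Write $\delta_{21}=\sum_{i\geq1}V^i[\epsilon z_i]$. In $W(\epsilon k)$ addition is componentwise, and an element of $W(k)$ with residue $t$ acts on the $i$-th component by $t^{q^i}$. The lower left block of our equation therefore reads
$$
y=\bar Cz_1,\qquad z_i=-\bar C^{(q^i)}z_{i+1}\quad(i\geq1).
$$
By Lemma \ref{nilp} we get $y=0$. Thus $f_e$ is injective on $k$-points and on tangent vectors. Since $T$ is proper and $\CN_e$ is separated, $f_e$ is a closed immersion.

Both sides of \eqref{localiso} are power series rings in $r(n-r)$ variables over $\Lambda_m$, and the relative tangent space of $T$ at $x$ has dimension $r(n-r)$. Lift the surjection from the left side onto $\hat\CO_{T,x}$ to a homomorphism into the right side. This lift is bijective on relative cotangent spaces, hence an isomorphism.
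\end{proof}

\begin{proof}[Proof of Theorem \ref{mainA}]
For a general $T$ choose $\CN_\infty^{a,m}\supset T$ and restrict $f_e$. Let $\gamma_e$ converge to $\gamma_\infty$, and choose $c$ such that $\pi^c\gamma_e^{\pm1}$ is integral for $e\gg0$ and for $e=\infty$. Let $(X,X',\tilde U)$ be a lift of $(g,U)$ as in Lemma \ref{exist}. Then
$$
(\pi^c\gamma_eX,\ X'\pi^c\gamma_e^{-1},\ \tilde U)
$$
is a lift of the $(a+c)$-bounded pair $(\gamma_\infty g,U)$, and its precision tends to infinity with $e$. By $(\ast)$ we obtain $\gamma_e\circ f_e=f_e\circ\gamma_\infty$ for $e\gg0$. The case $\gamma_e=1$ shows that $f_e$ is independent of $(a,m)$ for $e\gg0$, which is (i). A direct sum of lifts is a lift of the direct sum, and this completes (iv).

Assertion (ii) is contained in Proposition \ref{closed}. For (iii), let $\zeta^c$ vanish on $T$. Take $m=cj$, and take $a$ such that $T^{(j)}\subset\CN_\infty^{a,m}$. Then $\zeta^m$ vanishes on $T^{(j)}$ and $\pi^m$ vanishes on $f_e(T)^{(j)}$. The claim now follows from \eqref{localiso}.
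\end{proof}

\section{Intersection numbers}\label{s:int}

In this section we prove Theorem \ref{mainB}. The derived intersection depends only on a normal cone, and we show that this cone can be read off modulo a fixed power of the uniformizer. The first step is the usual deformation to the normal cone.

Fix $e\le\infty$ and drop it from the notation. Let $I_i$ be the ideal of $Y_i$, and let $I=\sum I_i$ be the ideal of $Z$. The $\CO_Z$-module $\CE=\bigoplus_iI_i/II_i$ is locally free and surjects onto $I/I^2$.

\begin{lemma}\label{cone}
Assume that $Z$ is a noetherian scheme. The class of $\bigotimes_i^{\mathbb L}\CO_{Y_i}$ in $G_0(Z)$ is equal to the class of $\gr_I\CO\otimes^{\mathbb L}_{\Sym\CE}\CO_Z$.
\end{lemma}

\begin{proof}
Consider the extended Rees algebras $\CR=\bigoplus_{j\in\BZ}I^js^{-j}$ and $\CR_i=\bigoplus_{j\in\BZ}I_i^js^{-j}$. If $(y)$ is a regular sequence which locally generates $I_i$, then $\CO_{Y_i}[s]$ is the quotient of $\CR_i$ by the regular sequence $(y/s)$. Form the derived tensor product over $\CR$ of the complexes $\CR\otimes^{\mathbb L}_{\CR_i}\CO_{Y_i}[s]$. Locally it is the Koszul complex on generators of the ideal $(Is^{-1})$. Its homology is therefore coherent over $\CR/(Is^{-1})=\CO_Z[s]$. Its derived restrictions to $s=1$ and to $s=0$ are the two complexes in the statement. The two restriction maps $G_0(Z\times\mathbb A^1)\to G_0(Z)$ coincide.
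\end{proof}

The next lemma is a mixed characteristic variant of the invariance of associated graded rings under small perturbations, comp.\ \cite{ST}. Let $A$ be a noetherian ring, $z\in A$ a non-zero-divisor, and $I=(y_0,\dots,y_l)$ an ideal with $y_0=z^c$, $c\geq1$. Let $K$ be the Koszul complex over $A[t_0,\dots,t_l]$ on the elements $y_0t_i-y_it_0$, $1\le i\le l$, and let $B=H_0(K)$. After inverting $z$, these elements form a regular sequence with quotient $A[1/z][t_0]$. Hence $H_1(K)$ is $z$-power torsion, and the Rees algebra $\bigoplus_{j\geq0}I^j$ is the quotient of $B$ by its $z$-power torsion $B_{\rm tors}$. Choose $d$ such that
\begin{equation}\label{d}
z^dH_1(K)=0,\qquad z^dB_{\rm tors}=0 .
\end{equation}
This condition is preserved by flat base change.

\begin{lemma}\label{perturb}
Let $m\geq2d+c$. Let $A'$ be a noetherian ring with a non-zero-divisor $z'$, and let $A/z^m\simeq A'/z'^m$ be an isomorphism which takes $z$ to $z'$. Let $y_0'=z'^c$, let $y_i'\in A'$ correspond to $y_i$, and put $I'=(y_0',\dots,y_l')$. Then $\gr_IA$ and $\gr_{I'}A'$ are the same quotient of $(A/I)[t_0,\dots,t_l]$.
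\end{lemma}

\begin{proof}
Define $K'$ and $B'$ in the same way, so that $K/z^m\simeq K'/z'^m$. There is an exact sequence
$$
0\to H_1(K)/z^m\to H_1(K/z^m)\to B[z^m]\to0,
$$
and a similar one for $K'$. The first shows that $z^{2d}$ kills $H_1(K/z^m)$. The second then shows that $z'^{2d}$ kills $B'[z'^m]$. As $m>2d$, it follows that $z'^{2d}$ kills $B'_{\rm tors}$.

If $z^{2d}x=z^my$ in $B$, then $x-z^{m-2d}y$ is torsion. Hence $B_{\rm tors}$ and $(B/z^m)[z^{2d}]$ have the same image in $B/z^{m-2d}$. The same holds for $B'$. Thus the two Rees algebras agree modulo $z^{m-2d}$. Since $z^{m-2d}\in I$, they agree modulo $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
We omit the index $\infty$ on ideals. Choose $c\geq 1$ with $\zeta^c\in I$. By Artin--Rees there is $j\geq2$ with $I^j\cap I_i\subset II_i$ for all $i$. Cover $Z_\infty$ by finitely many affine open formal subschemes of $\CX_\infty$. Choose generators of $I$ on each, starting with $\zeta^c$, and choose $d$ such that \eqref{d} holds on each, with $z=\zeta$. Then \eqref{d} holds in the completed local ring at every point of $Z_\infty(k)$.

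Let $m=\max(cj,2d+c)$. Enlarge $a$ so that the product $T$ of the schemes $\CN_\infty^{a,m}$ contains $Z_\infty^{(j)}$. The ideal $D$ of $T$ then lies in $I^j$. Take $e$ so large that $f_e$ is defined on $T$ and $f_e^{-1}(Y_{i,e})=T\cap Y_{i,\infty}$ for all $i$. Let $D_e$ and $I'$ be the ideals of $f_e(T)$ and $f_e(Z_\infty)$. Then
$$
I_e+D_e=I'.
$$
Every $k$-point of $Z_e$ lies in $\CX_e^a(k)=f_e(T(k))$, and hence in $f_e(Z_\infty)$. At such a point, the product of the isomorphisms \eqref{localiso} matches $D_e$ with $D$ and $I'$ with $I$. Since $\pi^m\in I'^j$, it follows that $D_e\subset I'^j$. By Nakayama's lemma $I_e=I'$. Therefore $f_e$ induces isomorphisms $Z_\infty\simeq Z_e$ and $I_e/I_e^2\simeq I/I^2$.

Next, $f_e$ induces surjections
$$
I_{i,e}/I_eI_{i,e}\longrightarrow(I_{i,e}+D_e)/(I_eI_{i,e}+D_e)\simeq(I_i+D)/(II_i+D)=I_i/II_i ,
$$
where the last equality holds by the choice of $j$. Source and target are locally free of the same rank. We obtain an isomorphism $\CE_e\simeq\CE_\infty$ which is compatible with the maps to $I/I^2$.

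Finally, $\gr_{I_e}\CO$ and $\gr_I\CO$ are the same quotient of $\Sym(I/I^2)$. Indeed, this can be checked after completion at each point of $Z_\infty(k)$, where it follows from \eqref{localiso} and Lemma \ref{perturb}. The theorem now follows from Lemma \ref{cone}.
\end{proof}

\section{The arithmetic fundamental lemma}\label{s:afl}

We recall the statement, which is due to W.~Zhang \cite{Z1}. Let $F=F_e$ and $E=E_e$, where $e\le\infty$. In this section $\CN$ and $\CN'$ are the unitary spaces of signature $(1,n-1)$ and $(1,n)$. The space of signature $(0,1)$ is $\Spf\breve O_e$, so direct sum gives a morphism $\iota\colon\CN\to\CN'$. The group $J$ of $\CN'$ is the unitary group of the form $(x,y)=\tr x\,b\,\bar y$ on $E^{n+1}$, where $b=\diag(\pi,1,\dots,1)$. Let $\Delta_\gamma\subset\CN\times\CN'$ be the graph of $\gamma\circ\iota$.

Let $u$ be the last basis vector. An element $s\in\GL_{n+1}(E)$ is \emph{regular semisimple} if the vectors $s^iu$, $0\le i\le n$, are linearly independent, and likewise the linear forms $\tr u\,s^i$. A regular semisimple element $s$ with $s\bar s=1$ \emph{matches} $\gamma\in J$ if $s=x^{-1}\gamma x$ for some $x\in\GL_n(E)\subset\GL_{n+1}(E)$. Put
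$$
\Int(\gamma)=\chi(\CO_{\Delta_1}\otimes^{\mathbb L}\CO_{\Delta_\gamma}),\qquad
\Orb(s,z)=\sum_h(-q^{-z})^{v(\det h)},\qquad
\omega(s)=(-1)^{v(\det(u,su,\dots,s^nu))}.
$$
Here $v$ is the valuation, and $h$ runs over the classes in $\GL_n(F)/\GL_n(O_F)$ for which $h^{-1}sh$ is integral. The AFL for $F$ is the identity
\begin{equation}\label{AFL}
\omega(s)\,\frac{d}{dz}\Big|_{z=0}\Orb(s,z)=-\Int(\gamma)\log q
\end{equation}
for all matching pairs. The left side does not change if $s$ is replaced by $\bar s$, so it is immaterial through which embedding of $E$ one identifies $J$ with a unitary group.

For $p$-adic fields, \eqref{AFL} was proved by W.~Zhang \cite{Z2} for $F=\BQ_p$ and $p>n$, and by Mihatsch and Zhang \cite{MZ} for arbitrary $F$ with $q>n$. The restriction on the odd number $q$ is removed in \cite{ZZ,LMZ}.

\begin{corollary}
The identity \eqref{AFL} for the fields $F_e$, $e\gg0$, implies the identity \eqref{AFL} for $F_\infty$. Hence the AFL holds over $\BF_q((\pi))$ for odd $q$.
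\end{corollary}

\begin{proof}
Let $s=x^{-1}\gamma x$ be a matching pair over $F_\infty$. We first approximate it by matching pairs. Choose matrices $\gamma_e'$ over $E_e$ which converge to $\gamma$. The product of the adjoint of $\gamma_e'$ with $\gamma_e'$ is $1+X_e$, where $X_e$ is self-adjoint and converges to $0$. As $p$ is odd, $\gamma_e=\gamma_e'(1+X_e)^{-1/2}$ is defined for $e\gg0$. It lies in $J_e$, converges to $\gamma$, and is regular semisimple.

Define a conjugate-linear map $\tau_e$ by $\tau_e(\gamma_e^iu)=\gamma_e^{-i}u$ for $0\le i\le n$. Then $(\tau_ey,\tau_ey')=(y',y)$, as one checks on this basis. Pairing against the basis $(\gamma_e^{-i}u)$, we deduce that the defining formula holds for all $i\in\BZ$. So $\tau_e$ is an involution which fixes $u$, preserves $u^\perp=E_e^n$, and conjugates $\gamma_e$ into $\gamma_e^{-1}$. It converges to the involution $y\mapsto x\,\overline{x^{-1}y}$, which fixes the columns of $x$. Approximate each of the first $n$ columns of $x$ by vectors $y_e\in E_e^n$, and replace $y_e$ by $(y_e+\tau_ey_e)/2$. We obtain $x_e\in\GL_n(E_e)$, with columns fixed by $\tau_e$, which converges to $x$. Then $s_e=x_e^{-1}\gamma_ex_e$ satisfies $s_e\bar s_e=1$, matches $\gamma_e$, and converges to $s$.

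Consider a lattice which is the direct sum of a lattice in the first $n$ coordinates and the span of $u$. If it is stable under $\gamma_e$, it contains the vectors $\gamma_e^iu$, and the forms $\tr u\,\gamma_e^i$ are integral on it. By convergence, it therefore lies between $\pi^a$ and $\pi^{-a}$ times the standard lattice, with one $a\geq 1$ for all $e\gg0$ and for $e=\infty$. The same holds for $s_e$ in place of $\gamma_e$.

Applied to the lattices $hO_E^{n+1}$, this shows that the sums defining $\Orb(s_e,z)$ and $\Orb(s,z)$ agree term by term for $e\gg0$. Also $\omega(s_e)=\omega(s)$ for $e\gg 0$.

Applied to the lattices \eqref{points}, it shows that the $k$-points of $Z_e=\Delta_1\cap\Delta_{\gamma_e}$ are bounded uniformly in $e$. For a point of $Z_\infty(R)$ with image $M$ in $\CN'$, the same bound applies to $M$ and to $M^\sharp$. Hence $\pi^{2a}$ kills $M/M^\sharp$. This is an invertible $R$-module on which $\pi$ acts as $\zeta$, so $\zeta^{2a}=0$ in $R$. Thus $Z_\infty$ is a quasi-compact scheme.

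The graphs are regularly embedded of codimension $n$, and they converge by Corollary \ref{equalizer}. Theorem \ref{mainB} gives $\Int(\gamma_e)=\Int(\gamma)$ for $e\gg0$. So \eqref{AFL} for $(s_e,\gamma_e)$ is the same identity as \eqref{AFL} for $(s,\gamma)$.
\end{proof}

\end{document}
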